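# Nonlinear long waves over an arbitrary bottom: uniform lifespan and the shallow-water limit at a step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full two-dimensional gravity water-wave equations over a bottom with no regularity and with depth variations of order one. We prove that well-prepared long waves of amplitude $\varepsilon$ exist on the nonlinear shallow-water time scale $1/\varepsilon$, uniformly in the shallowness parameter $\mu$ and in the bottom. The amplitude may be any positive power of $\mu$. For a vertical step we justify the nonlinear Saint-Venant transmission problem, show that the quantities continuous across the step are the discharge and the Bernoulli head, and describe the boundary layer. For periodic bottoms we justify a nonlinear homogenized system.

## 1. Introduction

### 1.1 Setting

Take gravity equal to one and fix $h_*\ge1$. A rest domain $\Omega$ is *admissible* if it is open, simply connected, and
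$$\mathbb R\times(-1,0)\subset\Omega\subset\mathbb R\times(-h_*,0).$$
Steps, overhangs and fractal bottoms are allowed, and $\Omega$ may depend on the small parameters.

Let $\eta$ be the surface elevation, $\psi$ the surface potential, and $v=\psi_x$. The *discharge* $q=K(\eta)v$ is the surface value of the stream function that vanishes on the bottom. The Dirichlet–Neumann operator is then $G(\eta)\psi=-q_x$ (see §2). The surface velocity $(V,B)$ and the *head* $p=-\psi_t$ are
$$B=\frac{\eta_xv-q_x}{1+\eta_x^2},\qquad V=v-\eta_xB,\qquad p=\eta+\tfrac12v^2-\tfrac12(1+\eta_x^2)B^2 .$$
With $u=(\eta,v)$ and $\mathcal W(u)=(p,q)$, the Zakharov–Craig–Sulem equations read
$$\partial_tu=\mathcal F(u):=-\sigma\,\partial_x\mathcal W(u),\qquad \sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.\tag{1.1}$$

We consider waves of amplitude $\varepsilon$ and length $1/\delta$. We write $\mu=\delta^2$, and $\tau=\delta t$ for the shallow-water time. Nonlinear effects become of order one at $\tau\sim1/\varepsilon$.

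### 1.2 Previous results

*Bottoms that are smooth on the scale of the wavelength.* The shallow-water limit for bounded $\tau$ is justified in [AL]. With large depth variations, the lifespan $\tau\sim1/\varepsilon$ was obtained by Bresch and Métivier [BM] for the Saint-Venant equations. For water waves it was obtained by Mésognon-Gireau [MG] with surface tension, and recently by Fradin and Melinand [FM] without it.

*Rough bottoms.* Alazard, Burq and Zuily [ABZ1] proved local well-posedness for arbitrary bottoms. The standard energy estimate grows at the rate $\|V_x\|_\infty$. Over a step this rate is $\varepsilon$ rather than $\varepsilon\delta$, so the estimate stops at $t\sim1/\varepsilon$. For $\varepsilon\gg\delta$, that is less than one wave period.

*A step.* Paulsen [P] justified the shallow-water limit of the *linear* equations, with rate $\mu^{1/4}$ in a broken $H^1$ norm. He notes that the derivation of the nonlinear transmission models, with their boundary layers, is open. Iguchi and Lannes [IL] proved well-posedness of the Saint-Venant transmission problem. Asymptotic models are derived in [C, MPM].

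*Oscillating bottoms.* Homogenized models go back to [RP]. Craig, Lannes and Sulem [CLS], and Gloria and Lee [GL], proved consistency for bottoms of amplitude $\sqrt\mu$. The latter describe the passage from consistency to convergence as a major open problem.

I know of no earlier uniform existence or convergence theorem for the nonlinear equations over a bottom with large variations on the scale of the depth.

### 1.3 New results

Fix $\kappa\in(0,1]$, as small as desired, and assume throughout that
$$\delta^{1/\kappa}\le\varepsilon\le\delta^\kappa .\tag{1.2}$$
A long wave over a rough bottom varies slowly in time but not in space. We therefore use the norms
$$|f(t)|_n=\sum_{j\le n}\delta^{-j}\Big(\|\partial_t^jf(t)\|_{W^{n,\infty}}+\delta^{1/2}\|\partial_t^jf(t)\|_{H^n}\Big).$$

**Theorem 1 (arbitrary bottoms).** For every $n$ there is $J=J(\kappa,n)$ with the following property. For every $R$ there are $T,C,\delta_0>0$, depending only on $\kappa,n,R,h_*$, such that the following holds. Let $\Omega$ be admissible, let $\delta\le\delta_0$, and let $(\eta^{\rm in},\psi^{\rm in})\in H^\infty\times H^\infty$ satisfy
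$$|u(0)|_J\le R\varepsilon,\tag{H}$$
where the time derivatives are computed from (1.1). Then the solution exists and is smooth for $|t|\le T/(\varepsilon\delta)$, and
$$|u(t)|_n\le C\varepsilon .\tag{1.3}$$
Moreover, let $m=K(0)^{-1}1$, the surface velocity of the flow of unit discharge through $\Omega$. Uniformly in $(t,x)$,
$$\partial_x(p,q)=O(\varepsilon\delta),\qquad v=mq+O(\varepsilon^2+\varepsilon\delta),\qquad \eta=p-\tfrac12m^2q^2+O(\varepsilon^3+\varepsilon^2\delta).\tag{1.4}$$

Hypothesis (H) is the bounded-derivative condition of [BK]: it says that the data contain no fast waves. In §6 we show that it holds automatically for long waves starting away from a step. We also show that, over any bottom, every linear wave with time frequencies $O(\delta)$ satisfies it after a correction of size $\varepsilon^2$.

**Theorem 2 (a step).** Let the depth be $h(x)=h_\pm\ge1$ for $\pm x>0$. Let $\zeta_0,\psi_0\in H^\infty$, with $\zeta_0$ and $\psi_0'$ vanishing near $0$, and put
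$$\eta^{\rm in}=\varepsilon\zeta_0(\delta x),\qquad\psi^{\rm in}=\varepsilon\delta^{-1}\psi_0(\delta x).$$
Let $\bar u=(\bar\eta,\bar v)$ solve, with the same data,
$$\begin{gathered}\bar\eta_t+\bar q_x=0,\qquad \bar v_t+\bar p_x=0\qquad(x\ne0),\\ \bar q=(h+\bar\eta)\bar v\ \text{ and }\ \bar p=\bar\eta+\tfrac12\bar v^2\ \text{ continuous at }x=0.\end{gathered}\tag{1.5}$$
There are $T,C>0$ such that, for small $\delta$, both $u$ and $\bar u$ exist for $|\tau|\le T/\varepsilon$, and
$$\begin{aligned}\delta^{1/2}\|(p,q)-(\bar p,\bar q)\|_{L^2}&\le C\varepsilon\sqrt{\mu(1+|\tau|)},\\ \delta^{1/2}\|u-\bar u\|_{L^2}&\le C\varepsilon\big(\mu^{1/4}+\sqrt{\mu|\tau|}\big).\end{aligned}$$

The solution itself has size $\varepsilon$ in this norm. So the relative error tends to zero on the whole nonlinear time scale whenever $\varepsilon\gg\mu$, that is, whenever nonlinearity dominates dispersion.

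For a step, $m-1/h$ decays exponentially, and (1.4) describes the boundary layer. To leading order, the surface changes by $\frac12q^2(h_-^{-2}-h_+^{-2})$ across it. Thus the potential-flow equations select the energy-conserving condition used in [LT]. They do not select continuity of the elevation, used in [IL, Example 4]. The linear theory cannot distinguish the two.

**Theorem 3 (periodic bottoms).** In Theorem 1, let $\Omega$ be a fixed periodic domain and let $J$ be large enough. Let $m_1,m_2$ be the means of $m,m^2$. For some $T,C>0$, the system
$$\partial_t\big(\bar p-\tfrac12m_2\bar q^2\big)+\bar q_x=0,\qquad \partial_t\big(m_1\bar q-m_2\bar p\bar q\big)+\bar p_x=0\tag{1.6}$$
has a classical solution on $|\tau|\le T/\varepsilon$ such that
$$\delta^{1/2}\|(p,q)-(\bar p,\bar q)\|_{L^2}\le C\varepsilon(\delta+\varepsilon^2)(1+|\tau|).$$

This gives convergence on the nonlinear time scale when $\varepsilon\gg\delta$.

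*Limitations.* The results are for one horizontal dimension. They do not cover $\varepsilon$ independent of $\mu$, which is the regime of [CLS, GL]. Formal asymptotics predict that a current over a step sheds lee waves that are exponentially small in the Froude number [CV]. This suggests that (1.5) is not the exact limit for fixed $\varepsilon$, but I do not prove that.

### 1.4 Method

The proof of Theorem 1 has three parts.

1. We build an approximate solution, slow in time, to arbitrary order (§3). Time derivatives replace space derivatives, as in [BK, BM, MG].
2. We bound the linearized flow uniformly up to time $1/(\varepsilon\delta)$ (§4). Its Hamiltonian is almost conserved but is indefinite at high frequency. At high frequency we use instead a rigorous version of the wave action of [BG]. This is the main new estimate.
3. We control high derivatives with a weight (§5). It exists because $V_x$ is the material derivative of a bounded function, up to $O(\varepsilon\delta)$.

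We use the following known result.

**Local theory** ([ABZ1]; [dP, Theorems 1.1–1.2]). For $H^\infty$ data with depth and Taylor coefficient $a$ bounded below by positive constants, there is a unique local $H^\infty$ solution. It continues as long as these lower bounds persist and $\|(\eta,V,B,a)\|_{W^{2,\infty}}+\|a_t\|_{L^\infty}$ stays bounded. Here $a=1+D_tB$, where $D_t=\partial_t+V\partial_x$.

**Conventions.** Put $\lambda=\delta^{\kappa/2}$, so that $\varepsilon,\delta\le\lambda^2$. By (1.2), high powers of $\lambda$ are smaller than any given power of $\varepsilon\delta$.

For functions of $(t,x)$, the notation $f=O(\rho)$ means $|f(t)|_n\le C\rho$, unless a norm is named. Here $n$ can be as large as we wish if $J$ is large. Each step below loses finitely many derivatives, and the number of steps does not depend on $\varepsilon$, $\delta$ or $\Omega$. So $J$ is found by counting backwards, and $\delta_0$ is chosen last.

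The function $\varphi\in C_c^\infty(-1,1)$ is even and equals $1$ near $0$. We write $\Lambda=(1-\partial_x^2)^{1/2}$ and
$$\mathcal H^s=H^s\times H^{s-1},\qquad X^s=H^s\times H^{s-1/2},\qquad Z^s=H^s\times H^{s+1/2}.$$
Thus $Z^s$ is the dual of $X^{-s}$.

## 2. The discharge operator

### 2.1 Elliptic estimates

We allow a general parametrization $x\mapsto(x+\xi(x),\eta(x))$ of the surface. Let $\mathcal V$ be the $H^1$ closure of the smooth functions in the fluid that have bounded support and vanish near the bottom. Extension by zero and vertical integration give $\|\Phi\|_{L^2}\lesssim\|\nabla\Phi\|_{L^2}$ on $\mathcal V$.

Define $\Psi\in\mathcal V$ and $K$ by
$$\int\nabla\Psi\cdot\nabla\Phi=\int_{\mathbb R}v\,\Phi(x+\xi,\eta)\,dx\quad(\Phi\in\mathcal V),\qquad K(\xi,\eta)v=\Psi(x+\xi,\eta).$$
Then $K$ is symmetric and $\langle Kv,v\rangle\approx\|v\|_{H^{-1/2}}^2$. Write $K(\eta)=K(0,\eta)$ and $K_0=K(0)$. For $X=x+\xi$, a change of variable gives
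$$K(\xi,\eta\circ X)[X_x\,v\circ X]=(K(\eta)v)\circ X.\tag{2.1}$$

Take $\xi=0$. By simple connectivity, $(\Psi_y,-\Psi_x)=\nabla\phi$ for some $\phi$. The surface trace of $\phi$ has derivative $v$. Also, $\nabla\phi$ is orthogonal to every $L^2$ gradient of a function vanishing near the surface. So $\phi$ is the variational potential of [ABZ1], and $G(\eta)\psi=-\partial_xK(\eta)\psi_x$.

We need estimates in $L^2$, $L^\infty$ and weighted norms at once. Call *lattice* a Banach space $\ell$ of sequences $(c_i)_{i\in\mathbb Z}$ whose norm is monotone in $|c_i|$, and on which the shift by $i$ has norm at most $C\langle i\rangle^N$. With a smooth partition of unity $\chi_i=\chi(\cdot-i)$, put
$$\|f\|_{\ell,s}=\big\|(\|\chi_if\|_{H^s})_i\big\|_\ell .$$
The lattice $\ell^2$ gives $H^s$, and $\ell^\infty$ gives the uniformly local space $H^s_{ul}$. Constants depend on $\ell$ only through $C$ and $N$.

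**Lemma 2.1.** Let $s\ge5/2$ and $1/2\le r\le s$ belong to $\frac12+\mathbb Z$. For $(\xi,\eta)$ small in $H^s_{ul}$, the operator $K(\xi,\eta)$ is an isomorphism from the $(\ell,r-1)$ space to the $(\ell,r)$ space. It depends analytically on $(\xi,\eta)$.

To estimate $D^lK[h_1,\dots,h_l]v$ in the $(\ell,r)$ norm, one may measure any one argument in the $(\ell,r)$ norm and the others in $H^s_{ul}$, with one derivative less for $v$. All bounds are uniform in $\Omega$.

*Proof.* Consider first, in $\Omega$, the problem
$$\int\nabla\Psi\cdot\nabla\Phi=\int(F\cdot\nabla\Phi+F_0\Phi)+\int v\,\Phi(\cdot,0).$$
If the data are supported near $x=i$, test with $e^{2c|x-i|}\Psi$, truncating the weight, as in [ABZ2]. For small $c=c(h_*)$, the Poincaré inequality bounds $e^{c|x-i|}\Psi$ in $H^1(\Omega)$.

Apply local regularity at the flat top and sum over $i$. In every lattice norm, and for every integer $j\ge0$, the solution operator is then bounded from
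$$F,F_0\in L^2(\Omega)\cap H^j(\{y>-\tfrac34\}),\qquad v\in H^{j-1/2}$$
to $H^1(\Omega)\cap H^{j+1}(\{y>-\frac12\})$. The same argument applies to Dirichlet data on the top.

Next set $f^\dagger(x,y)=\varphi(4y)\int\omega(x')f(x+yx')\,dx'$, where $\omega\in C_c^\infty$ has integral one. This extension has finite range and gains half a derivative. The map $(x,y)\mapsto(x+\xi^\dagger,y+\eta^\dagger)$ sends $\Omega$ onto the fluid domain. It turns our problem into the one above with $F=-Q\nabla\Psi$. Here $Q$ is an analytic function of $\nabla(\xi^\dagger,\eta^\dagger)$ that vanishes at zero, so it is supported in $y\ge-1/4$.

On the strip, $H^{s-1/2}_{ul}$ is an algebra and multiplies the $(\ell,r-\frac12)$ space. The Neumann series therefore converges, and can be differentiated term by term with the stated bounds. The Dirichlet problem gives $K^{-1}$ in the same way. ∎

The proof also allows interior sources. By symmetry and interpolation, $K$ and its derivatives map $H^{r-1}$ to $H^r$ for all real $r\in[1-s,s]$, and $K^{-1}$ maps back.

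It follows that $\mathcal F$ is analytic near $0$ in $\mathcal H^s_{ul}$. For $r\ge3/2$ as in the lemma,
$$\|D^l\mathcal F(u)[u_1,\dots,u_l]\|_{\mathcal H^{r-1}}\lesssim\|u_1\|_{\mathcal H^r}\prod_{i\ge2}\|u_i\|_{\mathcal H^s_{ul}}.\tag{2.2}$$
The corresponding bounds hold for $\mathcal W$, and with any lattice in place of $\ell^2$. They also hold for the map $\mathcal F(c,u)$ defined using $K(c,\eta)$ with $c$ constant, and for its $c$-derivatives.

**Lemma 2.2.** For $\eta$ small in $H^s_{ul}$, with $s$ large:

(a) $K(\eta)-\Lambda^{-1}$ is bounded from $H^{-1}$ to $H^1$.

(b) $\|K^{-1}(bf)-fK^{-1}b\|_{\ell,s-1}\lesssim\|b\|_{H^s_{ul}}\|f_x\|_{\ell,s}$ for $\ell=\ell^2$ and $\ell=\ell^\infty$.

(c) $m\ge1/h_*$.

*Proof.* (a) Let $D=-i\partial_x$ and $b=(1+i\eta_x)^{-1}$. For $-\frac12<z<0$ put
$$G(x,z)=b^{-1}(\Psi_y+i\Psi_x)(x,\eta(x)+z).$$
Since $\Psi_y+i\Psi_x$ is holomorphic, $G_z+D(bG)=0$. Also $G|_{z=0}=v-Dq$ and $\|G\|_{L^2}\lesssim\|v\|_{H^{-1/2}}$.

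Let $\Pi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\tilde G=\varphi(2z)\Pi(D)G$. Since $[D\Pi(D),b]$ is bounded on $L^2$,
$$\|\tilde G_z+D\tilde G\|\le\|1-b\|_\infty\|D\tilde G\|+C\|G\|.$$
The square of the left side equals $\|\tilde G_z\|^2+\|D\tilde G\|^2+\||D|^{1/2}\tilde G(\cdot,0)\|^2$. As $1-b$ is small and $v,q$ are real, we obtain $\|v-\Lambda q\|_{H^{1/2}}\lesssim\|v\|_{H^{-1/2}}$. So $K-\Lambda^{-1}$ maps $H^{-1/2}$ to $H^{3/2}$. Symmetry and interpolation give (a).

(b) On the $i$-th cell, replace $f$ by $f-f(i)$. Apply Lemma 2.1 in $\ell^1$ with weight $\langle i'-i\rangle^{-4}$. The norm on that cell is at most
$$C\|b\|_{H^s_{ul}}\sum_{i'}\langle i'-i\rangle^{-3}\|\chi_{i'}f_x\|_{H^s},$$
and Young's inequality concludes.

(c) By the maximum principle, the stream function in $\Omega$ with top value $1$ is at most $1+y/h_*$. Compare normal derivatives at $y=0$. ∎

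### 2.2 Linearization

We use Alinhac's good unknown, as in [L]:
$$\Gamma(\dot\eta,\dot v)=(\dot\eta,\nu),\qquad \nu=\dot v-(B\dot\eta)_x.$$
Differentiate the boundary relations $q=\Psi$ and $v=\Psi_y-\eta_x\Psi_x$, using $\Delta\Psi=0$. Then differentiate the formula for $p$. This gives
$$\dot q=V\dot\eta+K\nu,\qquad \dot p=(1+VB_x)\dot\eta+V\nu+B\dot q_x.\tag{2.3}$$
Hence $D\mathcal W(u)$ is symmetric:
$$\langle D\mathcal W\dot u,\dot u'\rangle=\int(1+VB_x)\dot\eta\dot\eta'+V(\nu\dot\eta'+\nu'\dot\eta)+\nu'K\nu .$$

For any time-dependent $u$, whether or not it is a solution, put $a=1+D_tB$ and $M=\operatorname{diag}(a,K(\eta))$. Put also $\mathcal P=\partial_t-D\mathcal F(u)$. Substituting (2.3) gives
$$\Gamma\mathcal P=\mathcal L\Gamma,\qquad \mathcal LY=Y_t+\partial_x(VY+\sigma MY).\tag{2.4}$$

For small $u$, the operator $M:X^s\to Z^s$ is an isomorphism. Equip $Z^0$ with the inner product $(w,w')_M=\int M^{-1}w\cdot\overline{w'}$. Then
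$$A=iM\sigma\partial_x$$
is symmetric, and $w,Aw\in Z^s$ holds exactly when $w\in Z^{s+1/2}$. So $A$ is self-adjoint with domain $Z^{1/2}$. By iteration, interpolation and duality,
$$\|\langle A\rangle^{2s}w\|_{Z^0}\approx\|w\|_{Z^s}.\tag{2.5}$$

## 3. A slow approximate solution

**Proposition 3.1.** Given $N$, assume (H) with $J$ large. Then there are $T>0$ and $u^a=O(\varepsilon)$, defined for $|t|\le2T/(\varepsilon\delta)$, such that
$$u^a(0)=u(0),\qquad \partial_tu^a-\mathcal F(u^a)=O(\delta^N).$$

*Proof.* Put
$$M_0=\operatorname{diag}(1,K_0),\quad U=M_0u,\quad \mathsf D=-M_0\sigma\partial_x,\quad g(U)=\mathcal W(M_0^{-1}U)-U.$$
Equation (1.1) becomes
$$\partial_tU=\mathsf DW,\qquad W=U+g(U).$$
Let $g_2$ be the quadratic part of $g$. For $(\cdot,\cdot)_{M_0}$, the operator $\mathsf D$ is skew-adjoint and $Dg_2(U)$ is symmetric.

Let $P$ be the spectral projector on $\{|\mathsf D|\le1\}$. By (2.5), all Sobolev norms are equivalent on its range. Since $W_x=-\sigma M_0^{-1}\mathsf DW$, the inequality $\|f\|_\infty^2\lesssim\|f\|_2\|f_x\|_2$ gives
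$$\|W\|_{W^{n,\infty}}\lesssim\delta^{1/2}\|W\|_{Z^{n+1}}+\delta^{-1/2}\|\mathsf DW\|_{Z^{n+1}}.\tag{3.1}$$
Sobolev embedding gives
$$F=O(\rho)\quad\Longrightarrow\quad \mathsf D^{-1}P^\perp\partial_tF=O(\delta^{1/2}\rho).\tag{3.2}$$

Let $\varpi(t)=\varepsilon+\mathbf 1_{|\delta t|\le1}$, so that $\delta\int\varpi\,dt\lesssim1$ on our interval. We construct pairs with $\partial_tU_l=\mathsf DW_l$ and $U_l(0)=U(0)$. Their defects will satisfy
$$f_l:=U_l+g(U_l)-W_l=O(\varepsilon\lambda^l\varpi)$$
and vanish to high order at $t=0$.

**Step 1: the first approximation.** Let $(U,W)$ be the exact local solution. Let $e(t)$ be $\varphi(\delta t)$ times a high-order Taylor polynomial at $t=0$ of
$$U-PW+g_2(PW)=P^\perp W-g(U)+g_2(PW).$$
By (H) and (3.2), $e=O(\varepsilon\lambda\varpi)$. In the range of $P$, solve the ordinary differential equation
$$\partial_t\big[z-Pg_2(z)+Pe\big]=\mathsf Dz,\qquad z(0)=PW(0).$$
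By the choice of $e$, the functions $z$ and $PW$ agree to high order at $t=0$.

Put $\mathsf B=PDg_2(z)P$, $z_j=\delta^{-j}\partial_t^jz$ and $e_j=\delta^{-j}\partial_t^je$. Then
$$(1-\mathsf B)\partial_tz_j=\mathsf Dz_j+\delta\sum_{i=1}^j\binom jiPDg_2(z_i)z_{j+1-i}-\delta Pe_{j+1}.\tag{3.3}$$
For $n\ge3$ define
$$\mathcal E^2=\delta\sum_{j\le n}((1-\mathsf B)z_j,z_j)_{M_0},\qquad b=\max_{j<n}\|z_j\|_{W^{4,\infty}}.$$
Initially $\mathcal E+b\lesssim\varepsilon$.

While $b$ is small, (3.3) gives $\|\mathsf Dz_j\|_{Z^0}\lesssim\delta^{1/2}(\mathcal E+\varepsilon)$ for $j<n$. Hence $b\lesssim\mathcal E+\varepsilon$ by (3.1). In each product in (3.3), at least one index is less than $n$. Pairing (3.3) with $z_j$ therefore gives
$$|\mathcal E'|\lesssim\delta(\mathcal E+\varepsilon)\mathcal E+\delta\varepsilon\varpi .$$
So, for small $T$, the solution $z$ exists and is $O(\varepsilon)$ on $|t|\le2T/(\varepsilon\delta)$.

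Set
$$U_1=z-g_2(z)+e,\qquad W_1=z+\mathsf D^{-1}P^\perp\partial_tU_1 .$$
Then $\partial_tU_1=\mathsf DW_1$ and $U_1-z=O(\varepsilon\lambda)$. By (3.2), $W_1-z=O(\delta^{1/2}\varepsilon\varpi)$. Thus
$$f_1=e+[g(U_1)-g_2(z)]-(W_1-z)=O(\varepsilon\lambda\varpi).$$
It vanishes to high order at $t=0$, because $(U_1,W_1)$ agrees with $(U,W)$ to high order there.

**Step 2: the corrections.** Suppose $(U_l,W_l)$ is given, with $U_l-z=O(\varepsilon\lambda)$. In the range of $P$, solve the linear equation
$$\partial_t\big[(1-\mathsf B)d-Pf_l\big]=\mathsf Dd,\qquad d(0)=0.$$
The solution vanishes to high order at $0$. The same energy estimate, together with (3.1) and $\delta\int\varpi\lesssim1$, gives $d=O(\varepsilon\lambda^l)$. Add to $(U_l,W_l)$ the increments
$$\dot U=d-Dg_2(z)d-f_l,\qquad \dot W=d+\mathsf D^{-1}P^\perp\partial_t\dot U .$$
They satisfy $\partial_t\dot U=\mathsf D\dot W$ and $\dot U-d=O(\varepsilon\lambda^l\varpi)$. The new defect is
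$$f_{l+1}=(d-\dot W)+\big[g(U_l+\dot U)-g(U_l)-Dg_2(z)\dot U\big]+Dg_2(z)(\dot U-d).$$
Its three terms are $O(\delta^{1/2}\varepsilon\lambda^l\varpi)$, $O(\varepsilon^2\lambda^{l+1})$ and $O(\varepsilon^2\lambda^l\varpi)$. Each is $O(\varepsilon\lambda^{l+1}\varpi)$, which completes the induction.

Finally take $u^a=M_0^{-1}U_l$ with $l$ large. Its residual is $\sigma\partial_xf_l$. ∎

## 4. Uniform linear stability

**Proposition 4.1.** Let $\mathcal L$ be the operator (2.4) associated with any $u^a=O(\varepsilon)$ on $|t|\le2T/(\varepsilon\delta)$. If $Y(0)=0$, then for $0\le t\le T/(\varepsilon\delta)$,
$$\|Y(t)\|_{X^{-1/4}}\lesssim\int_0^t\|\mathcal LY\|_{X^{-1/4}}\,dt' .$$

*Proof.* The adjoint equation is
$$\mathcal L^\sharp w:=D_tw-iAw=w_t+(M+V\sigma)\sigma w_x=0 .$$
Let $w$ be a real solution with smooth data, and put $\mathfrak n(t)=\|w(t)\|_{Z^{1/4}}$. By duality and density, it suffices to construct a function $\mathcal E(t)$ with
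$$\mathcal E\approx\mathfrak n^2,\qquad|\mathcal E'|\lesssim\varepsilon\delta\,\mathfrak n^2.\tag{4.1}$$

**Step 1: Lagrangian windows.** Fix $t$. Let $X$ solve $\partial_sX=V(t+s,X)$ with $X(0,x)=x$, and put $\mathcal T_sf=f\circ X(s)$. For $|s|\le2/\lambda$, the displacement $\xi=X-x$ satisfies $\|\partial_s^j\xi\|_{W^{n,\infty}}\lesssim\lambda^{j+1}$.

By (2.1), the function $\tilde w(s)=\mathcal T_sw(t+s)$ solves
$$\tilde w'=i\tilde A(s)\tilde w,\qquad \tilde A=i\tilde M\sigma\partial_x,\qquad \tilde M=\operatorname{diag}\big((a\circ X)/X_x,\ K(\xi,\eta\circ X)\big).$$
Lemma 2.1 gives, for all $j$ and $r$ that we need,
$$\|\partial_s^j\tilde M\|_{X^r\to Z^r}+\|\partial_s^j\tilde A\|_{Z^{r+1/2}\to Z^r}\lesssim\lambda^j.\tag{4.2}$$
Note that differentiating in $s$ does not increase the order of these operators.

Kato's theory [K] gives well-posedness. Differentiating $(\tilde w,\tilde w)_{\tilde M}$ and $(\tilde w',\tilde w')_{\tilde M}$ shows that the $Z^0$ and $Z^{1/2}$ energies grow at rate $O(\lambda)$. By interpolation,
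$$\|\tilde w(s)\|_{Z^{1/4}}\approx\mathfrak n(t+s)\approx\mathfrak n(t)\qquad(|s|\le2/\lambda).$$

**Step 2: time filters.** For a symbol $\gamma(\omega)=\int\check\gamma(s)e^{i\omega s}ds$, define the Eulerian and Lagrangian filters
$$\mathsf E_\gamma w(t)=\int\check\gamma(s)\varphi(\lambda s)\,w(t+s)\,ds,\qquad \mathsf L_\gamma w(t)=\int\check\gamma(s)\varphi(\lambda s)\,\mathcal T_sw(t+s)\,ds .$$
They commute with $\partial_t$ and with $D_t$, respectively.

Choose a smooth nondecreasing $\beta$, equal to $0$ for $\omega\le4$ and to $1$ for $\omega\ge5$. Then $k(s)=s\check\beta(s)$ is a Schwartz function whose symbol is supported in $[4,5]$. Put
$$\chi(\omega)=1-\beta(\omega)-\beta(-\omega),\qquad w^{\rm hi}=\mathsf L_\beta w,\qquad w^{\rm lo}=\mathsf L_\chi w=w-w^{\rm hi}-\overline{w^{\rm hi}}.$$
Then $\mathcal L^\sharp w^{\rm hi}=f$ and $\mathcal L^\sharp w^{\rm lo}=-f-\bar f$, where
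$$f(t)=i\int k(s)\varphi(\lambda s)\frac{\tilde A(s)-\tilde A(0)}{s}\,\tilde w(s)\,ds .$$

These time averages are smooth in space. Indeed $\tilde w=\mathcal R(\tilde w+\tilde w')$, where $\mathcal R=(1+i\tilde A)^{-1}$ and its $s$-derivatives gain half a derivative. For a compactly supported operator kernel $\mathcal K$, integration by parts gives
$$\int\mathcal K\tilde w\,ds=\int\big(\mathcal K\mathcal R-(\mathcal K\mathcal R)'\big)\tilde w\,ds.$$
Iterating and using (4.2), we obtain for every $n$
$$\|w^{\rm lo}\|_{Z^n}\lesssim\mathfrak n,\qquad\|f\|_{Z^n}\lesssim\lambda\mathfrak n.\tag{4.3}$$

**Step 3: frequency localization of $f$.** We claim that if $\gamma$ is a constant plus a Schwartz function, and $\gamma=0$ near $[4,5]$, then
$$\|\mathsf E_\gamma f\|_{Z^n}\lesssim\varepsilon\delta\,\mathfrak n.\tag{4.4}$$
In the Lagrangian frame based at $t$,
$$\mathsf E_\gamma f(t)=\iint\check\gamma(s')k(s)\,\mathcal C(s',s)\,\tilde w(s'+s)\,ds\,ds',$$
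where
$$\mathcal C(s',s)=i\varphi(\lambda s')\varphi(\lambda s)\,\mathcal T_{s'}^{-1}\frac{\tilde A(s'+s)-\tilde A(s')}{s}.$$
Extend $\tilde w$ by zero outside the window. The derivatives of $\mathcal C$ of order $j$ have norm at most $C\lambda^j$ from $Z^{1/4}$ to $Z^{-j-1}$.

Expand $\mathcal C$ at $(0,0)$ with a remainder of order $j$. Every polynomial term contributes zero. Indeed $(s^\alpha\check\gamma)*(s^{\alpha'}k)=0$, because the two symbols have disjoint supports. Hence $\|\mathsf E_\gamma f\|_{Z^{-j-1}}\lesssim\lambda^j\mathfrak n$. Interpolating with (4.3) in $Z^{2n+j+1}$ gives $\|\mathsf E_\gamma f\|_{Z^n}\lesssim\lambda^{j/2}\mathfrak n$. Taking $j$ large proves (4.4).

**Step 4: almost conserved quantities.** Choose nonnegative $\chi_0,\chi_1\in C_c^\infty$ as follows:

- $\chi_0$ is even, equals $1$ on $[-2,2]$, and is supported in $[-3,3]$;
- $\chi_1$ equals $1$ on $[2,6]$ and is supported in $[1,7]$.

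Put
$$w^0=\mathsf E_{\chi_0}w^{\rm lo},\qquad w^+=w^{\rm hi}+\mathsf E_{\chi_1}w^{\rm lo}.$$
Over a time $s$, the Eulerian coefficients of $\mathcal L^\sharp$ change by at most $C\varepsilon\delta|s|$. So (4.3) gives $\|[\mathcal L^\sharp,\mathsf E_{\chi_i}]w^{\rm lo}\|_{Z^n}\lesssim\varepsilon\delta\mathfrak n$.

The remaining terms in $\mathcal L^\sharp w^0$ and $\mathcal L^\sharp w^+$ are
$$-\mathsf E_{\chi_0}(f+\bar f)\qquad\text{and}\qquad\mathsf E_{1-\chi_1}f-\mathsf E_{\chi_1}\bar f.$$
They are covered by (4.4) and its complex conjugate. Therefore
$$\|\mathcal L^\sharp w^0\|_{Z^n}+\|\mathcal L^\sharp w^+\|_{Z^n}\lesssim\varepsilon\delta\,\mathfrak n.\tag{4.5}$$

For $w^+$ we use the *action*
$$\mathcal N(w)=\int i\sigma w_x\cdot\bar w=(Aw,w)_M,$$
which is a bounded Hermitian form on $Z^{1/4}$. Since $M+V\sigma$ is symmetric, $\int\sigma w_x\cdot(M+V\sigma)\sigma\bar w_x$ is real. Hence
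$$\frac d{dt}\mathcal N(w^+)=2\operatorname{Re}\int i\sigma w^+_x\cdot\overline{\mathcal L^\sharp w^+}.\tag{4.6}$$

For $w^0$, which is real and smooth, we use the symmetric operator
$$\mathbb S=\sum_{j<j_0}(-M^{-1}V\sigma)^jM^{-1},\qquad\text{where }\varepsilon^{j_0}\le\varepsilon\delta.$$
Both $\mathbb S_t$ and $\mathbb S(M+V\sigma)-1$ are of size $\varepsilon\delta$, with a finite loss of derivatives. Also $\int\sigma w^0_x\cdot w^0=0$. By (4.3) and (4.5),
$$\Big|\frac d{dt}\langle\mathbb Sw^0,w^0\rangle\Big|\lesssim\varepsilon\delta\,\mathfrak n^2.\tag{4.7}$$
Define $\mathcal E=\langle\mathbb Sw^0,w^0\rangle+\mathcal N(w^+)$.

**Step 5: coercivity.** Fix $t$ and write $A=A(t)$. The sign $\simeq$ will mean equality up to $C\lambda\mathfrak n$ in $Z^{1/4}$. Duhamel's formula gives
$$\tilde w(s)=e^{isA}w+\int_0^se^{i(s-s')A}F(s')\,ds',\qquad\|F(s')\|_{Z^{-1/4}}\lesssim\lambda|s'|\,\mathfrak n .$$
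Insert this in $\mathsf L_\beta w$. The first term is $\simeq\beta(A)w$.

For the second term, exchange the integrals. A direct bound, combined with one integration by parts, gives for $s'>0$
$$\Big|\int_{s'}^\infty\frac{k(s)}s\varphi(\lambda s)e^{i(s-s')\omega}ds\Big|\lesssim\frac1{\langle\omega\rangle\,s'\langle s'\rangle^2},$$
and similarly for $s'<0$. The factor $1/s'$ is cancelled by the bound on $F$. By (2.5), $\langle A\rangle^{-1}$ maps $Z^{-1/4}$ to $Z^{1/4}$. Thus $w^{\rm hi}\simeq\beta(A)w$. Complex conjugation changes $A$ into $-A$, so also $w^{\rm lo}\simeq\chi(A)w$.

By (4.3), $(\partial_s-iA)w^{\rm lo}(t+s)$ is bounded by $C\lambda\mathfrak n$ in $Z^{1/4}$ for $|s|\le1/\lambda$. Duhamel's formula then gives $\mathsf E_{\chi_i}w^{\rm lo}\simeq\chi_i(A)w^{\rm lo}$. Consequently
$$w^0\simeq\chi_0(A)w,\qquad w^+\simeq\beta_0(A)w,\qquad\beta_0=\beta+\chi_1\chi .$$
Here $\beta_0=0$ for $\omega\le1$ and $\beta_0=1$ for $\omega\ge2$. Up to an error $C\lambda\mathfrak n^2$, we therefore have
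$$\mathcal E=\big([\chi_0^2(A)+A\beta_0^2(A)]w,w\big)_M .$$
Since $w$ is real, its spectral measure is even. The even part of $\chi_0^2+\omega\beta_0^2$ is comparable to $\langle\omega\rangle$. So $\mathcal E\approx\mathfrak n^2$ by (2.5).

We have also shown that $\|w^+\|_{Z^{1/4}}\lesssim\mathfrak n$. With (4.5)–(4.7), this proves (4.1). ∎

## 5. Proof of Theorem 1

By reversibility we consider $t\ge0$. We may assume that $n$ exceeds a large absolute constant, so that all coefficients below have enough bounded derivatives. Let $k=2n+11$. Choose $N=N(\kappa,n)$ so large that
$$\rho:=\delta^{N/(2k+1)-1}\qquad\text{satisfies}\qquad\rho^{1/2}\le\varepsilon\delta^{n+1}.$$
Take $u^a$ from Proposition 3.1 with residual $O(\delta^{2N+1})$, and put $r=u-u^a$.

Write $r^{(j)}=\partial_x^jr$. For an operator $\mathcal A$, write $\mathcal A'=[\partial_x,\mathcal A]$. Unless stated otherwise, $\Gamma,\mathcal P,\mathcal L$ are associated with the exact solution $u$. Define
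$$Y=\Gamma r^{(k)}+k\Gamma'r^{(k-1)}.$$
On an interval $[0,t_1]$ with $t_1\le T/(\varepsilon\delta)$, assume
$$\|r\|_{\mathcal H^{-1/4}}\le\delta^N,\qquad\|r\|_{\mathcal H^k}+\|Y\|_{X^0}\le1.\tag{5.1}$$

Interpolation gives $\|r\|_{\mathcal H^{k-1/2}}\le\delta\rho$. Differentiating the equation in time and using (2.2), we get $\|\partial_t^jr\|_{\mathcal H^{k-1/2-j}}\lesssim\rho$ for $j\le n$. So (1.3) holds on $[0,t_1]$. By the local theory, it remains only to improve (5.1).

**Step 1: the low norm.** By (2.2) and interpolation,
$$\|\mathcal P_{u^a}r\|_{\mathcal H^{1/2}}\lesssim\|r\|_{\mathcal H^{5/2}}^2+\delta^{2N}\lesssim\delta^{3N/2}.$$
The operators $\Gamma_{u^a}^{\pm1}$ are bounded on $\mathcal H^s$, and $\mathcal H^{1/2}\subset X^{-1/4}\subset\mathcal H^{-1/4}$. Apply Proposition 4.1 to $\Gamma_{u^a}r$, using (2.4). We obtain
$$\|r\|_{\mathcal H^{-1/4}}\lesssim\delta^{3N/2}/(\varepsilon\delta)\ll\delta^N.$$

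**Step 2: the equation for $Y$.** By (2.1), $\mathcal F(u)(\cdot+c)=\mathcal F(c,u(\cdot+c))$. Differentiate this $k$ times, and also $k-1$ times, at $c=0$. We find that both
$$\mathcal Pu^{(k)}+k\mathcal P'u^{(k-1)}\qquad\text{and}\qquad\mathcal Pu^{(k-1)}$$
are sums of terms
$$\partial_c^iD^l\mathcal F(0,u)[u^{(k_1)},\dots,u^{(k_l)}],\qquad k_j\le k-2,\quad\textstyle\sum k_j\le k.$$
The same identities hold for $u^a$, up to its residual. Subtract them.

Apply (2.2) with the highest derivative in $\mathcal H^{3/2}$ and the other arguments in $\mathcal H^{5/2}_{ul}$. Only $\mathcal H^{k-1/2}$ norms of $u$ and $r$ occur. Those of $u$, and all norms of $u^a$, are at most $C\delta^{-1/2}$. Hence
$$\|\mathcal Pr^{(k)}+k\mathcal P'r^{(k-1)}\|_{\mathcal H^{1/2}}+\|\mathcal Pr^{(k-1)}\|_{\mathcal H^{1/2}}\lesssim\rho .$$

Let $Y^-=\Gamma r^{(k-1)}$. Identity (2.4) and its commutator with $\partial_x$ give
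$$\mathcal LY+k\mathcal L'Y^-=\Gamma\big(\mathcal Pr^{(k)}+k\mathcal P'r^{(k-1)}\big)+k\Gamma'\mathcal Pr^{(k-1)}.$$
The right side is $O(\rho)$ in $\mathcal H^{1/2}\subset X^0$.

Both $Y^-$ and $\partial_xY^--Y=(1-k)\Gamma'r^{(k-1)}$ are $O(\rho)$ in $X^0$. Interpolating with (5.1),
$$\|Y^-\|_{X^{1/2}}+\|Y\|_{X^{-1/2}}\lesssim\rho^{1/2}.\tag{5.2}$$
Now $\mathcal L'=\partial_x(V_x+\sigma M')$, and $M':X^s\to Z^s$ is bounded by (2.1) and Lemma 2.1. Therefore
$$\mathcal LY+kV_xY=O(\rho^{1/2})\quad\text{in }X^0.$$

Write $Y=(\zeta,\Lambda^{1/2}\theta)$ and $\mathsf T=\partial_x\Lambda^{-1/2}$. By Lemma 2.2(a) and (5.2), we may replace $K$ by $\Lambda^{-1}$. By the symbolic calculus, $[\Lambda^{-1/2},V]\partial_x\Lambda^{1/2}+\frac12V_x$ has order $-1$. We obtain, with errors in $L^2$,
$$\begin{aligned}D_t\zeta+(k+1)V_x\zeta+\mathsf T\theta&=O(\rho^{1/2}),\\ D_t\theta+(k+\tfrac12)V_x\theta+\mathsf T(a\zeta)&=O(\rho^{1/2}).\end{aligned}\tag{5.3}$$

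**Step 3: the weight.** Put $\mathfrak m=K(\eta)^{-1}1/(1+\eta_x^2)$. By Lemma 2.2(c), $\mathfrak m$ is bounded above and below. Also $\|\mathfrak m_t\|_\infty\lesssim\varepsilon\delta$.

We have $V=(v+\eta_xq_x)/(1+\eta_x^2)$ and $v=K^{-1}q$. Moreover $q_x=-\eta_t$ is of size $\varepsilon\delta$. So Lemma 2.2(b) gives $\|V-\mathfrak mq\|_{W^{1,\infty}}\lesssim\varepsilon\delta$. Both $V_x$ and $D_t\log\mathfrak m$ therefore equal $q\mathfrak m_x$ up to $C\varepsilon\delta$, and
$$\|D_t\log\mathfrak m-V_x\|_\infty\lesssim\varepsilon\delta.\tag{5.4}$$

Let
$$\varrho=a^{-1/2}\mathfrak m^{2k+1/2},\qquad E=\int\varrho\,(a\zeta^2+\theta^2)\approx\|Y\|_{X^0}^2.$$
The operator $\mathsf T$ is skew-adjoint and $[\mathsf T,\varrho]$ has order $-1/2$. By (5.2) and (5.3),
$$E'=\int\varrho a\zeta^2\big[D_t\log(\varrho a)-(2k+1)V_x\big]+\int\varrho\theta^2\big[D_t\log\varrho-2kV_x\big]+O(\rho^{1/2}).$$
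Put $\gamma=\frac12\varrho\,(D_t\log a-V_x)$, which is of size $\varepsilon$. By (5.4),
$$E'=\int\gamma\,(a\zeta^2-\theta^2)+O(\varepsilon\delta E+\rho^{1/2}).$$

The remaining integral is a time derivative up to small errors. Let $\mathsf S=-\partial_x\Lambda^{-3/2}$, so that $\mathsf S\mathsf T=1-\Lambda^{-2}$. Both $\mathsf S$ and $[V\partial_x,\mathsf S]$ have order $-1/2$. So (5.2) and (5.3) give
$$\frac d{dt}\int\gamma\,\zeta\,\mathsf S\theta=\int\gamma\,(\theta^2-a\zeta^2)+O(\rho^{1/2}).$$
Thus $\tilde E=E+\int\gamma\zeta\,\mathsf S\theta$ is comparable to $E$, vanishes at $t=0$, and satisfies $\tilde E'\lesssim\varepsilon\delta\tilde E+\rho^{1/2}$. Hence
$$\|Y\|_{X^0}^2\lesssim\rho^{1/2}/(\varepsilon\delta)\le\delta^n .$$
Finally $\|r\|_{\mathcal H^k}\lesssim\|Y\|_{X^0}+\rho$. This improves (5.1), and proves the lifespan and (1.3).

**Step 4: the profile.** Equation (1.1) gives $\partial_x(p,q)=O(\varepsilon\delta)$, and hence $B=O(\varepsilon^2+\varepsilon\delta)$. By Lemma 2.2(b),
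$$v=K_0^{-1}q+O(\varepsilon^2)=mq+O(\varepsilon^2+\varepsilon\delta).$$
Inserting these in the definition of $p$ gives (1.4). ∎

## 6. Data satisfying (H)

**Proposition 6.1.** Fix $J$, and let $\delta$ be small.

(a) The data of Theorem 2 satisfy (H), with $R$ independent of $\varepsilon$ and $\delta$.

(b) Let $\Omega$ be admissible and $R_0\ge1$. Let $U_*$ be real, lie in the spectral subspace $\{|\mathsf D|\le R_0\delta\}$, and satisfy $\delta^{1/2}\|U_*\|_{Z^0}\le R_0\varepsilon$. Then there are data satisfying (H), with $R$ independent of $\varepsilon,\delta,\Omega$, such that $u(0)=M_0^{-1}U_*+O(\varepsilon^2)$.

*Proof.* We use one observation in both parts. Suppose that at $t=0$ we have $\hat u=O(\varepsilon)$ and $\partial_t\hat u-\mathcal F(\hat u)=O(\delta^N)$, with $N$ large and with $J$ time derivatives. By induction and (2.2), the first $J$ time derivatives generated by the datum $\hat u(0)$ differ from those of $\hat u$ by $O(\delta^{N-1})$ in Sobolev norms. So $\hat u(0)$ satisfies (H), and so does every datum sufficiently close to it in $H^\infty$.

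(a) Let $u_\pm$ be the local solutions with the same data over the flat bottoms of depth $h_\pm$. The corresponding maps $\mathcal W_\pm$ commute with translations. Hence $\partial_t^ju_\pm(0)$ is a sum of compositions of the maps $D^l\mathcal W_\pm$, applied to $x$-derivatives of the data of total order $j$. So $u_\pm=O(\varepsilon)$ at $t=0$.

The data have norm $O(\delta^N)$ in the lattice with norm $\sup_i\langle i\rangle^{-N}|c_i|$. By Lemma 2.1, the functions $u_\pm$, their flattened stream functions $\Psi_\pm$, and their time derivatives at $t=0$ are $O(\delta^N)$ for bounded $x$. Here $N$ is arbitrary.

Let $\theta_\pm$ be smooth, equal to $1$ for $\pm x\ge2$ and to $0$ for $\pm x\le1$. Put $\hat u=\theta_-u_-+\theta_+u_+$. Then $\theta_-\Psi_-+\theta_+\Psi_+$ solves the flattened elliptic problem for $\hat u$ over the step, up to an error supported in a bounded range of $x$. That error and its time derivatives at $t=0$ are $O(\delta^N)$. The observation applies.

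(b) We work with Taylor polynomials in $t$ of degree $J+1$, writing $W_j=\partial_t^jW(0)$. Let $\Pi$ be the spectral projector on $\{|\mathsf D|\le R_0\delta\}$. Given a polynomial $G$, define $W=\mathcal RG$ by
$$W_{j+1}-G_{j+1}=\mathsf DW_j\quad(0\le j\le J),\qquad \Pi W_0=0,\qquad\Pi^\perp W_{J+1}=0 .$$
Solve upwards in $j$ on the range of $\Pi$, and downwards on its complement. Together with (3.1), this shows that $G=O(\rho)$ implies $\mathcal RG=O(\rho)$ at $t=0$.

Let $U^0$ be the Taylor polynomial of $e^{t\mathsf D}U_*$, and set $U^{l+1}=U^0+(\mathcal R-1)g(U^l)$. By induction, $U^{l+1}-U^l=O(\varepsilon^{l+2})$. Also
$$\partial_tU^{l+1}=\mathsf D\big(U^{l+1}+g(U^l)\big)$$
through order $J$. For large $l$, the observation applies to $M_0^{-1}U^l$.

Finally, derivatives of $H^\infty$ functions are dense in $H^\infty$. So an arbitrarily small change of the datum gives $\psi^{\rm in}\in H^\infty$. ∎

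## 7. Proof of Theorem 2

Theorem 1 and Proposition 6.1(a) give $u=O(\varepsilon)$ on the required interval. Put $W=(p,q)$. Let $\mathcal U(x,\cdot)$ be the local inverse of
$$\mathcal W^{SV}(\eta,v)=\big(\eta+\tfrac12v^2,\ (h+\eta)v\big).$$
The matrix $\partial_W\mathcal U$ is symmetric and positive definite.

**Step 1: the limit problem.** In the variable $\bar W=(\bar p,\bar q)$, problem (1.5) reads
$$\partial_W\mathcal U(x,\bar W)\,\bar W_t+\sigma\bar W_x=0,\qquad\bar W\text{ continuous}.$$

We use [IL, §6.1]. A strictly hyperbolic $2\times2$ transmission problem with a noncharacteristic interface, satisfying the Lopatinskii condition, is locally well posed for compatible data in broken $H^2$. Here the Lopatinskii condition holds because the outgoing eigenvectors at rest, $(1,\pm\sqrt{h_\pm})$, are independent. Our data are compatible because they vanish near $0$.

In the variables $(\tau,\delta x)$, consider
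$$\bar E=\sum_{j\le2}\int\partial_W\mathcal U\,\partial_\tau^j\bar W\cdot\partial_\tau^j\bar W.$$
By the equation, $\bar E$ is equivalent to the square of the broken $H^2$ norm. In its derivative the interface terms cancel, so $|d\bar E/d\tau|\lesssim\bar E^{3/2}$. Since $\bar E(0)\lesssim\varepsilon^2$, the solution exists for $|\tau|\le T/\varepsilon$. In the original variables, $\|\bar W\|_\infty\lesssim\varepsilon$ and $\|\bar W_t\|_\infty\lesssim\varepsilon\delta$.

**Step 2: the relation between $u$ and $W$.** For $l=1,2$, consider the lattice with norm
$$\inf\Big\{\sup_i\langle i\rangle^2|c_i'|+\delta^{1/2-l}\|c''\|_{\ell^2}\ :\ c=c'+c''\Big\}.$$
Write $f=O_l(\rho)$ if the functions $\delta^{-j}\partial_t^jf$ are bounded by $C\rho$ in the associated Sobolev norms. Thus $f$ is a layer of size $\rho$ near the step, plus a term of size $\rho\delta^l$. We claim that
$$\tilde u:=(\theta_-+\theta_+)\,\mathcal U(x,W)\qquad\text{satisfies}\qquad u-\tilde u=O_2(\varepsilon).\tag{7.1}$$

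Use the trial stream function $(y+h)\tilde v(x)$, which vanishes on the bottom. Its Laplacian is $(y+h)\tilde v_{xx}$. On $y=\tilde\eta$, its trace is $(h+\tilde\eta)\tilde v$ and its conormal derivative is $\tilde v-(h+\tilde\eta)\tilde\eta_x\tilde v_x$.

Suppose that $\tilde u_{xx}=O_l(\varepsilon)$. Since $W_x=O(\varepsilon\delta)$, products of two first derivatives of $\tilde u$ are $O_2(\varepsilon)$. Lemma 2.1 with sources, and the formula for $p$, then give
$$\mathcal W(\tilde u)-\mathcal W^{SV}(\tilde u)=O_l(\varepsilon).$$
For $|x|\ge2$ we have $\mathcal W^{SV}(\tilde u)=W$. Therefore $\mathcal W(u)-\mathcal W(\tilde u)=O_l(\varepsilon)$.

Now $\mathcal W=M_0+$ higher-order terms. So a bound $u-\tilde u=O_l(\rho)$ implies $u-\tilde u=O_l(\varepsilon+\varepsilon\rho)$. Start from the trivial value $\rho=\varepsilon\delta^{-l}$ and iterate finitely many times. This gives $u-\tilde u=O_l(\varepsilon)$.

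The hypothesis $\tilde u_{xx}=O_l(\varepsilon)$ holds for $l=1$, because $W_x=O(\varepsilon\delta)$. We deduce $u_x=O_1(\varepsilon)$. Hence $W_{xx}=-\sigma u_{xt}=O_2(\varepsilon)$, and the hypothesis holds for $l=2$. This proves (7.1).

The same trial function, applied to the data, gives $\|W(0)-\bar W(0)\|_{L^2}\lesssim\varepsilon\delta^{3/2}$. Similarly, $(\theta_-+\theta_+)(y+h)/h$ solves the problem defining $m$ up to a compactly supported error. So $m-1/h$ decays exponentially.

**Step 3: the error estimate.** Let $d=W-\bar W$ and $S=\partial_W\mathcal U(x,W)$. On each half-line $|S_t|+|S_x|\lesssim\varepsilon\delta$. By (7.1),
$$Sd_t+\sigma d_x=F_1+F_2,\qquad|F_1|\lesssim\varepsilon\delta\langle x\rangle^{-2},\qquad\|F_2\|_{L^2}\lesssim\varepsilon\delta^{5/2}+\varepsilon\delta\|d\|_{L^2}.$$

We use the Morawetz-type multiplier $d+\phi\,\sigma Sd$, where $\phi=-c\arctan x$ with $c>0$ small. No interface term appears, since $d$ is continuous and $\phi(0)=0$. The quantity
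$$E=\int Sd\cdot d+\phi\,Sd\cdot\sigma Sd\approx\|d\|_{L^2}^2$$
satisfies
$$E'+c\int\langle x\rangle^{-2}Sd\cdot d\lesssim\varepsilon\delta E+\varepsilon\delta^{5/2}E^{1/2}+\varepsilon\delta\int\langle x\rangle^{-2}|d|.$$
The last term is absorbed by the left side at the cost of $C\varepsilon^2\delta^2$. Gronwall's inequality gives, for $\tau\ge0$,
$$\delta E\lesssim\varepsilon^2\big(\mu^2+\mu\tau+\mu^2\tau^2\big).$$

This is the first estimate of the theorem when $\mu\tau\le1$. For larger $\tau$ that estimate follows from the uniform bounds. Negative times follow by reversibility. The second estimate follows from the first, since (7.1) gives $\|u-\mathcal U(x,W)\|_{L^2}\lesssim\varepsilon$. ∎

## 8. Proof of Theorem 3

Let $\vartheta=\delta+\varepsilon^2$ and $W=(p,q)$. Expand $K(\eta)$ at $\eta=0$ using (2.3). Since $\partial_xK_0v=O(\varepsilon\delta+\varepsilon^2)$, we get $q=K_0v+\eta v+O(\varepsilon\vartheta)$. With (1.4) and Lemma 2.2(b), this yields
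$$\eta=p-\tfrac12m^2q^2+O(\varepsilon\vartheta),\qquad v=mq-(K_0^{-1}m)\,pq+O(\varepsilon\vartheta).$$

The three coefficients are periodic. By symmetry of $K_0^{-1}$, the mean of $K_0^{-1}m$ is the mean of $m\,K_0^{-1}1$, which is $m_2$. Each coefficient minus its mean has a periodic primitive, and $W_x=O(\varepsilon\delta)$. Therefore
$$u=\bar{\mathcal U}(W)+\partial_x\Xi+O(\varepsilon\vartheta),\qquad\Xi=O(\varepsilon),$$
where $\bar{\mathcal U}(W)=\big(p-\tfrac12m_2q^2,\ m_1q-m_2pq\big)$.

Put $\tilde W=W+\sigma\Xi_t=W+O(\varepsilon\delta)$. Then (1.1) gives
$$\partial_t\bar{\mathcal U}(W)+\sigma\tilde W_x=O(\varepsilon\delta\vartheta).\tag{8.1}$$
In particular, $\tilde W$ solves (1.6) with residual $O(\varepsilon\delta\vartheta)$.

Let $\bar W(0)$ be the Fourier truncation of $\tilde W(0)$ to frequencies at most $\delta/\vartheta$. Since $\tilde W_x=O(\varepsilon\delta)$,
$$\delta^{1/2}\|\tilde W(0)-\bar W(0)\|_{L^2}\lesssim\varepsilon\vartheta.$$
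Since $\partial_x\partial_t\bar{\mathcal U}(W)=O(\varepsilon\delta^2)$, equation (8.1) gives $\|\partial_x^j\bar W(0)\|_{L^2}\lesssim\varepsilon\delta^{j-1/2}$ for $j\le2$.

The matrix $\partial_W\bar{\mathcal U}$ is symmetric and positive definite. As in Step 1 of §7, now without an interface, the solution $\bar W$ of (1.6) exists for $|\tau|\le T/\varepsilon$ and satisfies $\|\bar W_t\|_\infty\lesssim\varepsilon\delta$.

For $d=\tilde W-\bar W$, the energy $E=\delta\int\partial_W\bar{\mathcal U}(\tilde W)\,d\cdot d$ satisfies
$$|E'|\lesssim\varepsilon\delta E+\varepsilon\delta\vartheta E^{1/2}.$$
Hence $E^{1/2}\lesssim\varepsilon\vartheta(1+|\tau|)$, which proves the theorem. ∎
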